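\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{de}{Definition}[section]
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{theointro}{Theorem}
\newtheorem{corintro}[theointro]{Corollary}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\G}{\mathfrak G}
\newcommand{\h}{\mathfrak h}
\newcommand{\C}{\mathcal C}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title{Integrable measure equivalence rigidity of right-angled Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $W$ be a right-angled Coxeter group which has trivial center and is not virtually cyclic. We prove that the integrable self-couplings of $W$ all factor through one locally compact group $\G$ containing $W$ as a lattice if and only if every finite-index subgroup of $W$ has finite outer automorphism group, and we read this condition on the defining graph.

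When it holds, every finitely generated group $H$ that is $L^1$-measure equivalent to $W$ is a lattice in $\G$, up to a finite kernel. If moreover $W$ is irreducible and not virtually a lattice in a rank one Lie group, and $H$ has bounded finite subgroups, then $H$ is quasi-isometric to $W$. No hyperbolicity is assumed, and nothing needs to be known about the quasi-isometries of $W$: the group $\G$ is built out of the couplings.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background, history and motivation}

Following Gromov \cite{Gro}, a \emph{coupling} of two countable groups is a standard measure space on which they have commuting, free, measure-preserving actions, each with a fundamental domain of finite positive measure. The groups are then \emph{measure equivalent}. If they are finitely generated and the fundamental domains can be chosen so that the word lengths of both cocycles are integrable, the coupling is \emph{integrable} and the groups are \emph{$L^1$-measure equivalent} \cite{BFS}. Lattices in a common locally compact group are the model example of measure equivalence, and a rigidity theorem says that there is no other. Such theorems were proved by Furman for higher rank lattices \cite{Fur}, by Kida for mapping class groups \cite{Kid}, and, for integrable couplings, by Bader--Furman--Sauer for real hyperbolic lattices \cite{BFS}. The main step is always a measurable form of Mostow rigidity, called \emph{tautness} in \cite{BFS}: every self-coupling maps equivariantly to an ambient group, which is known in advance.

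Horbez and Huang \cite{HH} studied integrable couplings of right-angled Artin groups with finite outer automorphism group. They showed that a group with bounded finite subgroups admitting such a coupling is quasi-isometric to the Artin group, but that no single locally compact group contains all these groups as lattices. Their proof, like the work of Escalier--Horbez on graph products \cite{EH}, starts from the fact that a coupling recognizes the infinite vertex groups. This provides the ambient group, as the automorphism group of a building.

For right-angled Coxeter groups this starting point is missing, since a coupling does not see finite vertex groups. The class is also much more varied. It contains all right-angled Artin groups up to commensurability \cite{DJ}, lattices in real hyperbolic spaces and in Fuchsian buildings, Davis manifolds of all dimensions, and many other hyperbolic and non-hyperbolic groups, whose quasi-isometries are mostly not understood \cite{Dan}. To our knowledge, the literature contains rigidity theorems for their integrable couplings only when they are commensurable to groups covered by earlier results such as those above. In this paper we determine exactly which of them are taut.

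\subsection{A criterion for Mostow rigidity}

Let $\Gamma$ be a finite simplicial graph with vertex set $S$. The group $W=W_\Gamma$ is generated by $S$, with relations $s^2=1$ for $s\in S$, and $st=ts$ for adjacent $s,t$. We identify subsets of $S$ with induced subgraphs, and write $\lk(s)$ for the set of neighbours of $s$.

We call $K\subseteq S$ \emph{small} if it is the join of a (possibly empty) clique with a set
\[K_1\subseteq\{u,v\}\cup(\lk(u)\cap\lk(v)),\]
where $u,v$ are distinct non-adjacent vertices. The group generated by $K$ then has a finite-index subgroup that commutes with the infinite order element $uv$. We say that $K$ \emph{separates} $\Gamma$ if $S\setminus K$ has at least two connected components.

\begin{theointro}\label{main}
Let $W=W_\Gamma$ be a right-angled Coxeter group which has trivial center and is not virtually cyclic. The following are equivalent.
\begin{enumerate}
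\item No small subgraph separates $\Gamma$.
\item Every finite-index subgroup of $W$ has finite outer automorphism group.
\item There is a locally compact second countable group $\G$, containing $W$ as a lattice, such that every integrable self-coupling of $W$ has a measurable $(W\times W)$-equivariant map to $\G$.
\end{enumerate}
\end{theointro}

Here $W\times W$ acts on $\G$ by left and right multiplication. The assumption on the center is harmless, as the center is a finite direct factor. The equivalence of (1) and (2) is in the spirit of theorems of Paulin \cite{Pau} and Fioravanti \cite{Fio}, which derive a splitting from an infinite outer automorphism group. The main implication is from (1) to (3). It says that Dehn twists of finite-index subgroups are the only obstruction to Mostow rigidity among integrable couplings.

\subsection{Consequences and examples}

\begin{theointro}\label{lattices}
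Assume that $W$ satisfies the conditions of Theorem~\ref{main}. Then $\G$ can be chosen so that every finitely generated group $H$ that is $L^1$-measure equivalent to $W$ has a homomorphism to $\G$ whose kernel is finite and whose image is a lattice.
\end{theointro}

In particular, all groups connected to $W$ by a chain of common cocompact lattice envelopes are lattices in $\G$, up to finite kernels. This is the opposite of what happens for right-angled Artin groups \cite[Section~1.4]{HH}. We also obtain the counterpart of the main theorem of \cite{HH}.

\begin{corintro}\label{qi}
Assume moreover that $\Gamma$ is not a join, and that $W$ is not virtually isomorphic to a lattice in a simple Lie group of rank one. Let $H$ be a finitely generated group whose finite subgroups have bounded order. If $H$ is $L^1$-measure equivalent to $W$, then it is quasi-isometric to $W$.
\end{corintro}

The exception is needed, because uniform and non-uniform lattices of $\mathrm{Isom}(\mathbb H^3)$ are $L^1$-measure equivalent \cite{BFS}.

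If $\Gamma$ has no induced square, so that $W$ is hyperbolic, the small subgraphs are those generating virtually cyclic groups. In general, let $k$ be the largest size of a clique and $m$ the largest number of common neighbours of two vertices. Small subgraphs have at most $k+m+2$ vertices, so (1) holds as soon as the vertex connectivity of $\Gamma$ exceeds this number. This covers the $1$-skeleta of cubes of dimension at least $7$, and asymptotically almost every random graph of a fixed density $0<p<1$. These groups are not hyperbolic.

We do not identify $\G$ in general, and we do not know whether integrability can be dropped from Theorem~\ref{lattices}. Right-angled Artin groups are commensurable to Coxeter groups that fail (1), so the theorem of \cite{HH} is not a special case of ours.

\subsection{Discussion of the proof of the main theorem}

There is no candidate for $\G$ at the outset. We show instead that the integrable self-couplings form a compact semigroup, and find $\G$ as an idempotent in it.

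\medskip\noindent\textbf{Step 1: A vanishing theorem.} Let $Z$ be a possibly infinite measure-preserving $W$-space with an equivariant map to the visual boundary of the Davis complex. We show that integer-valued cocycles of $W$ in $L^1(Z)$ are coboundaries. By mass transport, a non-trivial cocycle would cut the Davis complex along the parallel set of a ray, and condition (1) forbids this. Here lies the substance of the graph condition.

\medskip\noindent\textbf{Step 2: A uniform bound.} We pull back a quasi-cocycle through the coupling. It counts pairs of consecutive edges in trees, as in the work of Brooks \cite{Bro} and Monod--Shalom \cite{MS}. The stabilizer of two disjoint walls has infinite centralizer, which puts the resulting module in the scope of Step 1. We deduce that every integrable coupling has fundamental domains whose cocycles have $L^1$-norm bounded by a constant \emph{depending only on $\Gamma$}.

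\medskip\noindent\textbf{Step 3: The locally compact group.} The bound applies to all powers of a coupling. An argument modelled on that of Adams \cite{Ada} shows that limits of couplings satisfying the bound are still couplings. Averaging powers then produces an idempotent. As for idempotent measures on compact groups \cite{KI}, it turns out to be a Haar measure.

\subsection{Structure of the paper}

Section~\ref{s:prelim} describes the Davis complex as seen from a point at infinity. Step 1 is carried out in Section~\ref{s:vanishing}. Section~\ref{s:couplings} fixes notation for couplings, and Steps 2 and 3 occupy Sections~\ref{s:bound} and~\ref{s:group}. The rigidity statements are proved in Section~\ref{s:proof}, and the remaining implications of Theorem~\ref{main} in Section~\ref{s:converse}.

\section{Preliminaries on the geometry of right-angled Coxeter groups}\label{s:prelim}

\emph{Until the end of Section~\ref{s:proof}, we assume that $W$ is as in Theorem~\ref{main} and satisfies condition (1).}

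\subsection{Walls and trees}

We refer to \cite{Dav,Sag} for the facts recalled here. Elements of $S$ are called \emph{letters}, and $W_L$ is the subgroup generated by $L\subseteq S$. The \emph{factors} of $L$ are the components of its complement graph, and $L$ is \emph{irreducible} if it has only one. We write $d$ for the word metric, $|w|=d(1,w)$, and $B_R$ for the ball of radius $R$ about $1$. We write $w\le w'$, and call $w$ a \emph{prefix} of $w'$, if $w$ lies on a geodesic from $1$ to $w'$.

The Davis complex $Y$ is a CAT(0) cube complex with vertex set $W$. Finitely many convex sets of vertices that pairwise meet have a common point. Each wall is fixed by a reflection and has a type in $S$, and walls can only cross if their types are adjacent. Let $\h(x,s)$ be the half-space that contains $xs$ but not $x$. For distinct letters $s,t$ we have
\begin{equation}\label{e:half}
\begin{cases}\h(xs,t)=\h(x,t)&\text{if $t\in\lk(s)$,}\\ \h(xs,t)\subseteq\h(x,s)\text{ and }\h(x,t)\cap\h(x,s)=\emptyset&\text{otherwise.}\end{cases}
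\end{equation}
The walls of type $s$ are the edges of a tree $\T_s$ with vertex set $W/W_{S\setminus\{s\}}$. The projections $\pi_s:W\to\T_s$ satisfy
\begin{equation}\label{e:dist}
d(x,y)=\sum_{s\in S}d(\pi_sx,\pi_sy).
\end{equation}

\begin{lemma}\label{basic}
\begin{enumerate}
\item Neither $S$ nor any link $\lk(s)$ is small. The complement of a small set is non-empty and connected.
\item Each $\T_s$ is regular of valence at least $3$, and $W$ is transitive on its half-trees.
\item Every non-trivial conjugacy class of $W$ is infinite.
\end{enumerate}
\end{lemma}

\begin{proof}
No factor of $S$ has one vertex, as the center is trivial. None has two, as its complement would be small and separating. Hence $S$ is not small. The link of $s$ separates $s$ from a non-neighbour, so it is not small either. The valence of $\T_s$ is the index of $W_{\lk(s)}$ in $W_{S\setminus\{s\}}$, which is at least $3$ because the factor containing $s$ has at least three vertices. Transitivity is clear. An element with finite conjugacy class has bounded displacement on each $\T_s$, so it acts trivially on each, and is trivial by \eqref{e:dist}.
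\end{proof}

\begin{lemma}\label{finite}
Let $t_1t_2\cdots$ be an infinite reduced word whose letters form an irreducible set $T$, each occurring infinitely often. Let $\h_i=\h(t_1\cdots t_{i-1},t_i)$, and let $I$ be the set of prefixes of the elements $t_1\cdots t_n$. Then each $\h_i$ contains $\h_j$ for all large $j$, and each element of $I$ is a prefix of all but finitely many elements of $I$.
\end{lemma}

\begin{proof}
Choose $i=i_0<\dots<i_k$ so that consecutive letters among the $t_{i_l}$ are non-adjacent and all letters of $T$ appear. Then $\h_{i_0}\supseteq\dots\supseteq\h_{i_k}$. If $j>i_k$, then $\h_j$ has the same type as one of these, so is contained in it. Thus an element of $I$ outside $\h_i$ is a prefix of $t_1\cdots t_{i_k}$, and both claims follow.
\end{proof}

\subsection{Orienting walls from a point at infinity}\label{s:orient}

Order $S$ once and for all. Let $\xi$ be a point of the visual boundary $\partial Y$. Let $s_0$ be the first letter such that a ray to $\xi$ crosses infinitely many walls of type $s_0$. The ray then defines an end $\eta$ of $\T_{s_0}$. Neither $s_0$ nor $\eta$ depends on the ray, so everything below is equivariant in $\xi$.

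A half-space is \emph{positive} if it lies in a half-space of type $s_0$ whose half-tree does not contain $\eta$. Any two positive half-spaces lie in a third, so they never cover $W$. A letter $s$ is \emph{ascending} at $x$ if $\h(x,s)$ is positive, \emph{descending} if the complement of $\h(x,s)$ is positive, and \emph{neutral} otherwise. Let $K_x$ be the set of non-ascending letters at $x$.

If $s$ is ascending at $x$, then $xs$ is a \emph{child} of $x$. We define \emph{descendants} and \emph{ancestors} accordingly, counting $x$ as both. The \emph{cone} $\C(x)$ is the set of descendants of $x$, and $\C_n(x)$ is the set of those at distance $n$. An ascending path never leaves a positive half-space, so it is a geodesic.

\begin{lemma}\label{cones}
Let $x\in W$.
\begin{enumerate}
\item The descending letters at $x$ form a non-empty clique, and $K_x$ is small.
\item If $s$ is ascending at $x$, then $K_{xs}=\{s\}\cup(K_x\cap\lk(s))$.
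\item $\C(x)=\{xw\mid w\text{ has no prefix in }K_x\}$, and this set is convex.
\item For every $n$, the set $\C_n(x)\cup\C_{n+1}(x)$ spans a connected graph.
\end{enumerate}
\end{lemma}

\begin{proof}
Some positive half-space contains $x$, and a minimal one gives a descending letter $s$. By \eqref{e:half}, every other letter that is not adjacent to $s$ is ascending. So the descending letters form a clique, which is joined to all neutral letters, and neutral letters remain neutral at $xs$. Iterating, the neutral letters at $x$ are adjacent to all letters of an infinite descending path. This path is a geodesic, so it involves two non-adjacent letters. This proves (1).

Assertion (2) follows from \eqref{e:half}. It gives the formula in (3) by induction on $|w|$, which exhibits $\C(x)$ as an intersection of half-spaces.

For (4), note that $S\setminus K_y$ is connected for each $y$, and that children $ys,yt$ with $s,t$ adjacent share the child $yst$. So two vertices of $\C_n(x)$ with a common parent in $\C_{n-1}(x)$ are connected within $\C_n(x)\cup\C_{n+1}(x)$. Now use induction on $n$.
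\end{proof}

Call a vertex \emph{principal} if it has exactly one descending letter.

\begin{lemma}\label{ancestors}
Every vertex $y$ has at most $(n+1)^{|S|}$ ancestors within distance $n$, at most $|S|$ principal ancestors at distance exactly $n$, and at least one principal ancestor.
\end{lemma}

\begin{proof}
Let $P_y$ be the set of positive half-spaces containing $y$, ordered by inclusion. Those of a given type form a chain. The map $x\mapsto P_y\setminus P_x$ is a bijection from the ancestors of $y$ to the finite downward closed subsets of $P_y$. Such a subset is determined by its number of elements of each type, which gives the first bound.

Descending letters at $x$ correspond to minimal elements of $P_x$. So an ancestor $x$ is principal exactly when $P_x=\{\h'\in P_y\mid\h'\supseteq\h\}$ for some $\h\in P_y$. Distinct choices of $\h$ of the same type give distinct distances $d(x,y)$, whence the second bound.

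For existence, we need some $\h\in P_y$ that lies in all but finitely many members of $P_y$. Enumerating $P_y$ compatibly with inclusion gives a descending ray from $y$ that leaves every member of $P_y$. Let $T\ni s_0$ be the set of letters occurring infinitely often on it. If $T$ had a factor not containing $s_0$, a late wall with type in that factor would cross all later walls of type $s_0$, contradicting the definition of positivity. So $T$ is irreducible, and Lemma~\ref{finite} applies to a tail of the ray.
\end{proof}

\begin{lemma}\label{fork}
There is $\ell=\ell(\Gamma)$ with the following property. Let $x\in W$ and $L\subseteq S$. Assume either that $L$ is not small, or that $L$ is irreducible, has at least three vertices and is not contained in $K_x$. Then $x$ has two descendants in $xW_L$, within distance $\ell$, whose cones are disjoint.
\end{lemma}

\begin{proof}
Suppose $L$ is not small. Then it has no factor with two vertices. Its one-vertex factors form a clique $L_0$ joined to the rest of $L$, so $L\not\subseteq K_x\cup L_0$. Passing to a factor of $L$, we are reduced to the second case.

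In that case, choose $s\in L$ such that $L\setminus\{s\}$ contains two non-adjacent letters $t,t'$. Take a walk in the complement graph of $L$ that starts outside $K_x$, visits every vertex, and ends at $s$. By Lemma~\ref{cones}(2), it spells an ascending path from $x$ to a vertex $y$ with $K_y\cap L=\{s\}$. The cones of $yt$ and $yt'$ are disjoint by \eqref{e:half}.
\end{proof}

\section{A vanishing theorem at infinity}\label{s:vanishing}

This section is devoted to the following statement. For a function $F$ on $W$, we write $|\nabla F|(x)=\sum_s|F(xs)-F(x)|$.

\begin{prop}\label{vanishing}
Let $(Z,\mu)$ be a standard $\sigma$-finite measure space with a measure-preserving right action of $W$. Let $z\mapsto\xi_z\in\partial Y$ and $z\mapsto F_z\in\Z^W$ be measurable. Assume that $\xi_{zg}=g^{-1}\xi_z$, that $F_{zg}(x)-F_z(gx)$ does not depend on $x$, and that $\int|\nabla F_z|(1)\,d\mu<\infty$.

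Then there is $U\in L^1(Z)$ such that $F_z(x)-F_z(1)=U(zx)-U(z)$ for almost every $z$ and all $x$.
\end{prop}

\subsection{Rays do not separate}

\begin{lemma}\label{ray}
Let $T\subseteq S$ be irreducible with at least two vertices. Let $Q$ be the set of letters adjacent to all of $T$, and let $S'=S\setminus Q$. Let $\sigma\subseteq T$ be a clique, and let $\C'$ be the set of elements of $W_{S'}$ with no prefix in $\sigma$. Let $I\subseteq\C'$ be as in Lemma~\ref{finite}.

Then every function $c$ on $\C'\setminus I$ that takes equal values at adjacent vertices is constant.
\end{lemma}

\begin{proof}
We work in the Cayley graph of $W_{S'}$, where $\C'$ and $I$ are convex. If $\kappa\subseteq T$ is a clique or a pair of non-adjacent vertices, then $Q\cup\kappa$ is small, so $S'\setminus\kappa$ is connected. For $w\in I$, let $\kappa_w$ be the set of $t\in S'$ such that $wt$ is shorter than $w$ or lies outside $\C'$. Since $\kappa_1=\sigma$ and $\kappa_{wt}=\{t\}\cup(\kappa_w\cap\lk(t))$ for $t\notin\kappa_w$, this is a clique in $T$.

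Suppose that $c$ takes two values $a_1\ne a_2$. Following geodesics from $1$, we see that $a_i$ is taken at a neighbour of some $w_i\in I$. If $w\in I$ has a neighbour $wt\notin\C'$, then $t\in\sigma$ and $t$ does not occur in $w$. By Lemma~\ref{finite} there are finitely many such $w$. Choose $y^*\in I$ above all of them and above $w_1,w_2$.

Follow an increasing path in $I$ from $y^*$ until its first letter $v$ that is not adjacent to all preceding ones. The preceding letters commute. Reordering them, we find in $I$
\[y^*\le y_0<y_1=y_0u<y_2=y_1v,\qquad\text{with $u,v$ distinct and non-adjacent.}\]

\emph{Shrinking $I$.} Start with $D=I$. For $j=0,1,2$ in turn, remove from $D$ its vertices that are incomparable with $y_j$, in order of decreasing distance to $y_j$. There are finitely many by Lemma~\ref{finite}. We claim that $c$ extends over each removed vertex $w$, still taking equal values at adjacent vertices.

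Let $\rho\subseteq T$ be the clique of first letters of geodesics from $w$ to $y_j$. For $r\in\rho$, the vertex $wr$ is still in $D$: it lies in $I$, it is closer to $y_j$, and if $j\geq1$ it lies above $y_{j-1}$, because $w$ and $y_j$ do. Now let $w'\neq w$ be such that $w$ lies on a geodesic from $y_j$ to $w'$. Then $w'$ is incomparable with $y_j$ and farther from it, so $w'\notin D$. This applies to $wt$ and $wtt'$ for $t,t'\in S'\setminus\rho$ with $t,t'$ adjacent. These vertices lie in $\C'$ because $w\not\le y^*$. Hence $c(wt)=c(wtt')=c(wt')$. As $S'\setminus\rho$ is connected, all neighbours of $w$ outside $D$ have the same value, which proves the claim.

At the end, $c$ is defined on the complement in $\C'$ of
\[D=\{w\mid w\le y_0\}\cup\{y_1\}\cup\{w\in I\mid w\ge y_2\}.\]
Call a letter $t$ \emph{free} at $w\in D$ if $wt\in\C'\setminus D$, and call $c(wt)$ its value. Two vertices of $D$ at distance $2$ have a common neighbour in $D$. So if $t,t'$ are adjacent free letters, then $wtt'\notin D$, and $t,t'$ have the same value.

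\emph{Moving the values to $y_1$.} Fix $i$, and let $w\in D$ be longest such that $w\le y_1$ and $w$ has a free letter of value $a_i$. It exists because $w_i$ qualifies. Suppose that $w\le y_0$. The connected graph $S'\setminus\kappa_w$ consists of the free letters and of the non-empty set of letters $r$ with $w<wr\in D$. So some free letter $t$ of value $a_i$ is adjacent to such an $r$, and $wr\le y_1$. If $wrt\notin D$, then $t$ is free at $wr$ with value $a_i$. If $wrt\in D$, then $r$ is free at $wrt$ with value $a_i$, and $wrt\le y_1$, because $u,v$ are not adjacent. Both cases contradict the choice of $w$. Hence $w=y_1$.

Thus $y_1$ has free letters of both values. But its free letters form the connected graph $S'\setminus\{u,v\}$, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{vanishing}}

For each $z$, orient the walls using $\xi_z$. We omit $z$ from the notation. We will use the mass transport principle: if $\Theta\ge0$ satisfies $\Theta(zg,x,y)=\Theta(z,gx,gy)$, then $\int\sum_y\Theta(z,1,y)\,d\mu=\int\sum_x\Theta(z,x,1)\,d\mu$.

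\medskip\noindent\textbf{Step 1: Reduction to a harmonic function.} Let $(x_n)$ be the random walk that moves from a vertex to a uniformly chosen child, with transition probabilities $p_n(x,y)$. By Lemma~\ref{fork} for $L=S$, wherever the walk is, it has probability at least $|S|^{-\ell}$ of reaching within $\ell$ steps a vertex that is not an ancestor of a given $y$. Hence $p_n(x,y)\le c_0\theta^n$ for constants $c_0$ and $\theta<1$. Mass transport and Lemma~\ref{ancestors} give, for the walk started at $1$,
\[\int\mathbb E\,|F(x_{n+1})-F(x_n)|\,d\mu\le\int\sum_yp_n(1,y)|\nabla F|(y)\,d\mu\le c_0\theta^n(n+1)^{|S|}\int|\nabla F|(1)\,d\mu .\]
This is summable. So for almost every $z$ and every starting point $x$, the sequence $F(x_n)$ converges almost surely and in mean to an integer $F_\infty$. Put $\bar F(x)=\mathbb E_xF_\infty$. Then $U=F(1)-\bar F(1)$ is integrable, hence so is $|\nabla\bar F|(1)$. It remains to show that $\bar F$ is constant.

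The value of $\bar F$ at a vertex is the mean of its values at the children, and $\bar F(x_n)\to F_\infty$ almost surely. Call $x$ \emph{pure} if $\bar F$ is constant on $\C(x)$, and \emph{mixed} otherwise. Ancestors of mixed vertices are mixed. Every mixed vertex has a mixed child: otherwise $\bar F$ would be constant on the children, by connectedness of $S\setminus K_x$, and thus on $\C(x)$.

\medskip\noindent\textbf{Step 2: If some vertex is mixed, then there is a mixed vertex $x$ such that the cones of any two mixed descendants of $x$ meet.} Let $V_n(x)=\sum_{y\in\C_n(x)}|\nabla\bar F|(y)$. If $x$ is mixed, then $F_\infty$ takes two distinct integer values with positive probability for the walk from $x$. So for large $n$, two values of $\bar F$ on $\C_n(x)$ differ by at least $1/2$, and $V_n(x)\ge1/2$ by Lemma~\ref{cones}(4). Consequently, if $x$ has $k$ mixed descendants with pairwise disjoint cones, then $\liminf V_n(x)\ge k/2$.

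On the other hand, mass transport and Lemma~\ref{ancestors} give
\[\int_{\{1\text{ is principal}\}}V_n(1)\,d\mu\le|S|\int|\nabla\bar F|(1)\,d\mu .\]
By Fatou's lemma, for almost every $z$ we have $\liminf V_n(x)<\infty$ at all principal vertices. Take a principal ancestor of a mixed vertex, and a largest family of its mixed descendants with pairwise disjoint cones. Any member of this family is as required.

\medskip\noindent\textbf{Step 3: All vertices are pure.} Suppose not, and take $x$ as in Step 2. We may replace $x$ by any mixed descendant. For mixed $y$, let $T(y)$ be the set of letters on ascending paths from $y$ to mixed vertices. This set decreases when $y$ is replaced by a mixed descendant. We may therefore assume that $T(y)=T_0$ for all mixed $y\in\C(x)$. There is then an ascending ray of mixed vertices from $x$ on which each letter of $T_0$ occurs infinitely often. Move $x$ along it, past an occurrence of each letter. By Lemma~\ref{cones}(2), each letter of $K_x$ is now either a descending letter in $T_0$, or adjacent to all of $T_0$.

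Cones are convex, so finitely many mixed descendants of $x$ have a common descendant, and the least one lies in $xW_{T_0}$. Let $J\subseteq xW_{T_0}$ consist of the ancestors in $\C(x)$ of all these least common descendants. Then $J$ contains every mixed vertex of $\C(x)$, and any two vertices of $J$ have a common descendant in $J$. By Lemma~\ref{fork}, the walk from $x$ almost surely leaves $J$.

Let $T$ be a factor of $T_0$. It has at least two vertices, since its letters recur in a reduced word. Define $Q,S',\C'$ as in Lemma~\ref{ray}, with $\sigma=K_x\cap T$. Note that $Q$ contains $T_0\setminus T$ and $K_x\setminus T$. Let $I$ be the image of $x^{-1}J$ under the retraction $W\to W_{S'}$ that kills $Q$. It is a directed, prefix-closed subset of $\C'\cap W_T$, in which each letter of $T$ occurs arbitrarily often. So it has the form required in Lemma~\ref{ray}.

Let $q\in W_Q$ satisfy $xq\in\C(x)$. Then $K_{xq}\setminus Q=\sigma$, so increasing paths in $\C'$ give ascending paths in $xq\C'$. For $w\in\C'\setminus I$, the vertex $xqw$ is not in $J$, so it is pure. By Lemma~\ref{ray}, $\bar F$ takes a single value $c(q)$ on $xq(\C'\setminus I)$. We will use the following observation.
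\begin{itemize}
\item[$(*)$] If $L\supseteq T$ is not small, every $w\in I$ is a prefix of an element of $(\C'\cap W_L)\setminus I$.
\end{itemize}
Indeed, if there is $t\in L\setminus(T\cup Q)$, take $wt$. Otherwise $T$ is a factor of $L$, so it has at least three vertices. Lemma~\ref{fork}, applied to $T$ at $xw$, gives two extensions of $w$ in $\C'\cap W_T$ with no common upper bound, and one of them is not in $I$.

If $r\in Q$ is ascending at $xq$, then $(*)$ for $L=\lk(r)$ gives $w\in\C'\setminus I$ in $W_{\lk(r)}$. The vertex $xqrw=xqwr$ is a child of the pure vertex $xqw$, so $c(qr)=c(q)$. Hence $c(q)=c$ does not depend on $q$.

Finally, the first vertex of the walk outside $J$ is pure, and has the form $xqw$ with $q$ as above and $w\in\C'$. By $(*)$ for $L=S$, it has a descendant in $xq(\C'\setminus I)$. So $\bar F=c$ on its cone. Thus $F_\infty=c$ almost surely for the walk from $x$, which contradicts the fact that $x$ is mixed.

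\medskip\noindent\textbf{Step 4: Neutral edges.} We now know that $\bar F$ is constant along every edge that is not neutral. Fix $s\in S$. Let $\delta(x)=|\bar F(xs)-\bar F(x)|$, which vanishes unless $s$ is neutral at $x$. If $t\in\lk(s)$ is ascending at $x$, then it is ascending at $xs$, so $\delta(xt)=\delta(x)$. By Lemmas~\ref{basic} and~\ref{fork}, each $x$ has at least $2^k$ descendants in $xW_{\lk(s)}$ within distance $k\ell$. Let $x$ send mass $\delta(x)$ to each of them. By Lemma~\ref{ancestors},
\[2^k\int\delta(1)\,d\mu\le(k\ell+1)^{|S|}\int\delta(1)\,d\mu<\infty\]
for all $k$. So $\delta=0$, and $\bar F$ is constant. \qed

\section{Measure equivalence couplings}\label{s:couplings}

Unless stated otherwise, a coupling $(\Omega,\mu)$ is a self-coupling of $W$. We write the two actions as $\omega\mapsto h\omega g$, and identities are understood almost everywhere. A \emph{chart} is a measurable map $f:\Omega\to W$ with $f(h\omega)=hf(\omega)$. A \emph{cochart} is a measurable map $f':\Omega\to W$ with $f'(\omega g)=g^{-1}f'(\omega)$. They correspond to fundamental domains $X=\{f=1\}$ for the left action and $X'=\{f'=1\}$ for the right action. The coupling is \emph{normalized} if $\mu(X)=\mu(X')=1$. The \emph{energies} are
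\[E(f)=\sum_{s\in S}\int_Xd(f(\omega),f(\omega s))\,d\mu,\qquad E(f')=\sum_{s\in S}\int_{X'}d(f'(\omega),f'(s\omega))\,d\mu .\]
The coupling is integrable exactly when it has a chart and a cochart of finite energy. The triangle inequality gives
\begin{equation}\label{e:energy}
\int_Xd(f(\omega),f(\omega g))\,d\mu\le|g|\,E(f),
\end{equation}
and likewise for cocharts. Exchanging the two actions gives a coupling $\check\Omega$, and exchanges charts with cocharts.

The \emph{composition} $\Omega_1\Omega_2$ is the quotient of $\Omega_1\times\Omega_2$ by $(\omega_1g,\omega_2)\sim(\omega_1,g\omega_2)$. It has the chart $(\omega_1,\omega_2)\mapsto f_1(\omega_1f_2(\omega_2))$, with fundamental domain $X_1\times X_2$. By \eqref{e:energy}, its energy is at most $E(f_1)E(f_2)$. The same holds for cocharts.

A \emph{factor map} between couplings is an equivariant map that sends one measure to the other. Two couplings are \emph{joinable}, written $\Omega_1\sim\Omega_2$, if they are factors of a common coupling. Relatively independent products show that this is an equivalence relation. It is compatible with composition.

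\section{A uniform bound on integrable cocycles}\label{s:bound}

We now prove the estimate announced in Step 2 of the introduction.

\begin{prop}\label{bound}
There is $C_0=C_0(\Gamma)$ such that every normalized integrable coupling has a chart and a cochart of energy at most $C_0$.
\end{prop}

\subsection{Almost cocycles at infinity}

Let $\B$ be the locally compact space of pairs $z=(\beta,\xi)$, where $\xi\in\partial Y$ and $\beta$ is a non-zero antisymmetric function from the oriented edges of $Y$ to $\{-1,0,1\}$. Let $W$ act by $(\beta,\xi)g=(\beta(g\,\cdot),g^{-1}\xi)$. For an invariant measure $\nu$ on $\B$, put
\[\|\nu\|=\sum_s\int|\beta(1,s)|\,d\nu,\qquad\operatorname{def}(\nu)=\sum_{\{s,t\}}\int|\beta(1,s)+\beta(s,st)+\beta(st,t)+\beta(t,1)|\,d\nu,\]
where the second sum is over the edges of $\Gamma$.

\begin{lemma}\label{almost}
For every $\delta>0$ there is $\eps>0$ such that, if $0<\|\nu\|<\infty$ and $\operatorname{def}(\nu)\le\eps\|\nu\|$, then some $U\in C_c(\B)$ satisfies
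\[\sum_s\int|\beta(1,s)+U(z)-U(zs)|\,d\nu\le\delta\|\nu\| .\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $\nu_n$ with $\|\nu_n\|=1$ and $\operatorname{def}(\nu_n)\to0$. The sets $\{\beta(1,s)\ne0\}$ are compact and open, and their translates cover $\B$. So a subsequence converges vaguely to an invariant Radon measure $\nu$, with $\|\nu\|=1$ and $\operatorname{def}(\nu)=0$. As $Y$ is simply connected, $\nu$-almost every $\beta$ is the coboundary of a function $W\to\Z$. Proposition~\ref{vanishing} gives $U\in L^1(\nu)$ for which the left-hand side vanishes. Approximate $U$ in $C_c(\B)$. The integrands are then continuous with compact support, so the inequality holds for $\nu_n$ when $n$ is large, a contradiction.
\end{proof}

\subsection{A quasi-cocycle and its coefficients}

Let $\E$ be the set of oriented segments of length $2$ in the trees $\T_s$. For $x,y\in W$, define $q(x,y)\in\ell^1(\E)$ as follows. Its value on a segment $e\subseteq\T_s$ is $1$ if $e$ lies on the geodesic from $\pi_sx$ to $\pi_sy$ with the same orientation, $-1$ if it does so with the opposite orientation, and $0$ otherwise. Then $q$ is equivariant and antisymmetric. In a tripod, only segments whose midpoint is the center fail to cancel. With \eqref{e:dist}, this gives
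\begin{equation}\label{e:q}
2d(x,y)-2|S|\le\|q(x,y)\|\le2d(x,y),\qquad\|q(x,y)+q(y,w)+q(w,x)\|\le6|S| .
\end{equation}

The next lemma adapts the argument showing that inner amenable groups are not properly proximal \cite{BIP}.

\begin{lemma}\label{boundary}
For every coupling $\Omega$ there is a measurable map $\lambda:\Omega\times\E\to\Prob(\partial Y)$ with $\lambda(h\omega g,he)=g^{-1}\lambda(\omega,e)$.
\end{lemma}

\begin{proof}
It suffices to define $\lambda(\cdot,e)$ for one $e$ in each orbit, invariantly under the stabilizer $W_e$. The segment $e$ consists of two disjoint walls. The product $a$ of their reflections has infinite order and commutes with $W_e$. Take any cochart $f'$ and put $y_n(\omega)=f'(a^n\omega)$, so that $y_n(\omega g)=g^{-1}y_n(\omega)$.

The left action has a fundamental domain, so $\mu(a^nA\cap A')\to0$ for all sets $A,A'$ of finite measure. Hence $y_n\to\infty$ in measure, on sets of finite measure. For $h\in W_e$ we have
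\[d(y_n(h\omega),y_n(\omega))=d(f'(ha^n\omega),f'(a^n\omega)).\]
This is a function on the finite measure space $\Omega/W$, and its distribution does not depend on $n$. Points of $Y$ that go to infinity at bounded distance from each other become close in $Y\cup\partial Y$. So any weak-$*$ limit of the maps $\omega\mapsto\delta_{y_n(\omega)}\in\Prob(Y\cup\partial Y)$ takes values in $\Prob(\partial Y)$, is $W_e$-invariant, and is right equivariant.
\end{proof}

To pass from $\ell^1(\E)$ back to $W$, we use injective hulls. Let $d_\infty$ be the metric of the graph on $W$ in which two vertices are adjacent if they lie in a common cube. Then $d_\infty\le d\le|S|d_\infty$. This graph is Helly: any family of pairwise intersecting balls has a common point \cite[Theorem~9.10]{Hae}. Let $\Delta$ be the set of functions $\psi$ on $W$ with $\psi(y)+\psi(y')\ge d_\infty(y,y')$ for all $y,y'$.

\begin{lemma}\label{retraction}
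One can assign to each $\psi\in\Delta$, measurably and equivariantly, a non-empty set $\Sigma(\psi)\subseteq W$, so that $d(y,y')\le|S|(2+\|\psi-\psi'\|_\infty)$ whenever $y\in\Sigma(\psi)$ and $y'\in\Sigma(\psi')$.
\end{lemma}

\begin{proof}
Put $\psi^*(y)=\sup_{y'}(d_\infty(y,y')-\psi(y'))$. By a construction of Dress \cite[Proposition~3.1]{Lan}, the iterates of $\psi\mapsto\frac12(\psi+\psi^*)$ converge pointwise to some $\bar\psi\in\Delta$ with $\bar\psi^*=\bar\psi$, and $\|\bar\psi-\bar\psi'\|_\infty\le\|\psi-\psi'\|_\infty$. Let $\Sigma(\psi)=\{\bar\psi\le1\}$. The balls of center $y$ and radius $\lceil\bar\psi(y)\rceil$ pairwise meet, and a common point $y_0$ has $\bar\psi(y_0)=\bar\psi^*(y_0)\le1$. The estimate follows from $d_\infty(y,y')\le\bar\psi(y)+\bar\psi(y')$.
\end{proof}

\subsection{Proof of Proposition~\ref{bound}}

By symmetry it is enough to treat charts. Let $f$ be a chart of finite energy $E$. For $(\omega,e)\in\Omega\times\E$, put
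\[\beta_{\omega,e}(x,xs)=q(f(\omega x),f(\omega xs))(e).\]
On $X\times\E\times\partial Y$, consider the measure obtained by integrating $\lambda(\omega,e)$ against $\mu$ and the counting measure. Restrict it to $\{\beta_{\omega,e}\neq0\}$, and let $\nu$ be its image in $\B$ under $(\omega,e,\xi)\mapsto(\beta_{\omega,e},\xi)$. As $X\times\E$ is a fundamental domain for the diagonal left action on $\Omega\times\E$, the measure $\nu$ is invariant. By \eqref{e:q},
\[2E-2|S|^2\le\|\nu\|\le2E,\qquad\operatorname{def}(\nu)\le6|S|^3 .\]

Let $\delta=1/(4|S|)$. If $E$ exceeds a constant depending only on $\Gamma$, Lemma~\ref{almost} provides a function $U$, which we extend by $0$ where $\beta=0$. Define $\tilde U(\omega)(e)=\int U(\beta_{\omega,e},\xi)\,d\lambda(\omega,e)(\xi)$. Then $\tilde U:\Omega\to\ell^1(\E)$ is left equivariant, and the functions
\[b_s(\omega)=\|q(f(\omega),f(\omega s))+\tilde U(\omega)-\tilde U(\omega s)\|\]
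satisfy $\sum_s\int_Xb_s\,d\mu\le2\delta E$. Put
\[\psi_\omega(y)=\|q(y,f(\omega))-\tilde U(\omega)\|+4|S| .\]
By \eqref{e:q}, we have $\psi_\omega\in\Delta$ and $\|\psi_\omega-\psi_{\omega s}\|_\infty\le b_s(\omega)+6|S|$. Choose $f_1(\omega)\in\Sigma(\psi_\omega)$ measurably on $X$, and extend $f_1$ to a chart. Since $\psi$ and $\Sigma$ are equivariant, $f_1(\omega)\in\Sigma(\psi_\omega)$ on all of $\Omega$. Lemma~\ref{retraction} gives
\[E(f_1)\le2\delta|S|E+8|S|^3=E/2+8|S|^3 .\]
Repeating this finitely many times brings the energy below a constant depending only on $\Gamma$. \qed

\section{Constructing the locally compact group}\label{s:group}

The outcome of this section is the following.

\begin{prop}\label{taut}
There is a locally compact second countable group $\G$, containing $W$ as a lattice, such that every coupling has at most one equivariant measurable map to $\G$, and every integrable coupling has one.
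\end{prop}

\subsection{Compactness}

Given a chart and a cochart on $\Omega$, associate to $\omega$ the maps $\phi(x)=f(\omega x)$ and $\phi'(y)=f'(y^{-1}\omega)$. This defines an equivariant map to the Polish space $\mathcal P=W^W\times W^W$, where
\[h(\phi,\phi')g=\bigl(x\mapsto h\phi(gx),\ y\mapsto g^{-1}\phi'(h^{-1}y)\bigr).\]
We first show that $\phi$ and $\phi'$ are uniformly almost inverse to each other.

\begin{lemma}\label{tight}
For all $C,\eps>0$ there is $R$ with the following property. Let $\Omega$ be a normalized integrable coupling, and let each of $a,b$ be a chart or a cochart of energy at most $C$. Then $\mu(a=1,\,|b|>R)\le\eps$.
\end{lemma}

\begin{proof}
It is enough to obtain a fixed multiple of $\eps$. Suppose first that $a=f$ is a chart and $b=f'$ a cochart. Fix $s\in S$. Let $A_{s,R}\subseteq X$ be the event that there are $y_1,y_2,y_3\in B_R$ such that the points $\pi_s\phi'(y_i)$ lie in three pairwise disjoint half-trees, and have their median within $R$ of $\pi_s1$. We claim that $\mu(A_{s,R})\to1$ as $R\to\infty$, uniformly in $\Omega,f,f'$.

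Let $\overline\T_s$ be the compact space obtained by closing the vertex set of $\T_s$ in $\{0,1\}^{\text{half-trees}}$. By \eqref{e:energy}, the laws on $X$ of $(\phi,\pi_s\phi')\in W^W\times(\overline\T_s)^W$ form a tight family. They are invariant under the continuous action $\omega\mapsto\phi(g)^{-1}\omega g$. Three disjoint half-trees determine the median of points chosen in them, so $A_{s,R}$ is an open condition. It therefore suffices to show that, for any limit law $P$, the image of the second coordinate almost surely meets three pairwise disjoint half-trees. Let $N$ be the invariant event that it does not. Let $p$ be the probability that $N$ occurs and the image meets a given half-tree. By Lemma~\ref{basic}(2), $p$ does not depend on the half-tree. Two complementary half-trees give $2p\ge P(N)$, and five disjoint ones give $5p\le2P(N)$. So $P(N)=0$, proving the claim.

Fix $R$ such that $A=\bigcap_sA_{s,R}$ has measure at least $1-\eps$. If $\omega g\in A$, then for each $s$ the point $\pi_sg$ is within $R$ of one of at most $|B_R|^3$ medians determined by $\omega$. By \eqref{e:dist}, the number of such $g$ is at most a constant $n=n(R)$. Hence $\mu(A\cap Z)\le n\mu(X'\cap Z)$ for every right invariant set $Z$. Take for $Z$ the set where $\phi'(B_R)$ has diameter larger than $D$. By \eqref{e:energy} and Markov's inequality, $n\mu(X'\cap Z)\le\eps$ for some $D=D(R,C,\eps)$. On $A\setminus Z$ we have $d(\pi_s1,\pi_s\phi'(1))\le R+D$ for all $s$, so $|f'|\le|S|(R+D)$. This settles the first case, and by symmetry the case where $a$ is a cochart and $b$ a chart.

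If $a,b$ are both charts, take a cochart of energy at most $C_0$, with domain $X'$. For suitable $R$ and then $R'$, the set $\{a=1\}$ lies in $X'B_R$ up to measure $\eps$, and $X'$ lies in $\{|b|\le R'\}$ up to measure $\eps/|B_R|$. By \eqref{e:energy}, $|b|$ is uniformly bounded on $\{|b|\le R'\}B_R$ outside a set of measure $\eps$. The case of two cocharts is symmetric.
\end{proof}

Let $\A_C$ be the convex set of invariant measures on $\mathcal P$ that make it a normalized coupling in which the chart $\phi(1)$ and the cochart $\phi'(1)$ have energy at most $C$. We give $\A_C$ the topology of weak convergence on $X=\{\phi(1)=1\}$. By Proposition~\ref{bound}, every normalized integrable coupling has a factor in $\A_{C_0}$.

For $\alpha_1,\alpha_2\in\A_C$, the composition of the two couplings, with its composite chart and cochart, has a factor $\alpha_1*\alpha_2\in\A_{C^2}$. On $X$, this is the law of $(\phi_1\circ\phi_2,\phi_2'\circ\phi_1')$ for independent samples. So the product $*$ is continuous.

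\begin{lemma}\label{compact}
The space $\A_C$ is compact and metrizable, and $\sim$ is a closed relation on it.
\end{lemma}

\begin{proof}
By Lemma~\ref{tight} and \eqref{e:energy}, the values of $\phi$ and $\phi'$ at each point are uniformly tight on $X$. So every sequence has a subsequence converging weakly on $X$. The limit extends to an invariant measure, and its energies are at most $C$ by Fatou's lemma. In the sum $\mu(X')=\sum_h\mu(X'\cap hX)$, each term converges and the tails are uniformly small by Lemma~\ref{tight}. So the limit is normalized.

A joining of two elements of $\A_C$ gives an invariant measure on $\mathcal P\times\mathcal P$, which is a coupling with two charts and two cocharts of energy at most $C$. The same argument shows that a sequence of joinings has a limit, and that no mass is lost in either marginal.
\end{proof}

\subsection{Reduced couplings}

Call a coupling $M$ \emph{reduced} if any two factor maps from the same coupling to $M$ agree. In that case:
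\begin{itemize}
\item[$(\dagger)$] if $\Lambda\to M$ and $\Lambda\to\Lambda_1$ are factor maps, the first factors through the second.
\end{itemize}
Indeed, the two maps to $M$ from the relatively independent product $\Lambda\times_{\Lambda_1}\Lambda$ agree. In particular, every coupling joinable with $M$ has a factor map to $M$, and every factor map defined on $M$ is an isomorphism.

\begin{lemma}\label{reduced}
Every normalized integrable coupling $\Omega$ has a reduced factor.
\end{lemma}

\begin{proof}
Self-joinings of $\Omega$ correspond to equivariant Markov operators on $L^2(\Omega)$, that is, positive contractions $V$ such that $V$ and $V^*$ preserve integrals. These operators form a convex semigroup. Let $X$ be the domain of a chart of finite energy. Applying Lemma~\ref{tight} to the two charts that it induces on a self-joining, we get $\int_{B_RX}V1_X\ge1-\eps$ with $R$ independent of $V$, and likewise for $V^*$. So a weak limit of such operators preserves the integral of $1_X$. By equivariance and positivity it preserves all integrals, and so does its adjoint. Thus the semigroup is weakly closed.

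By the mean ergodic theorem for semigroups of contractions \cite{AB}, the orthogonal projection $P$ onto the common fixed vectors belongs to the semigroup. Being a Markov projection, $P$ is the conditional expectation onto a $\sigma$-finite invariant $\sigma$-algebra. This defines a factor $M$ of $\Omega$.

The function $P1_X$ is integrable and its left translates sum to $1$. So the left action on $M$ has finite stabilizers and a Borel transversal. The same holds on the right. The left stabilizer of a point of $M$ is invariant under the right action, so it defines a function on $\Omega/W$. Its law is a conjugation-invariant probability measure on the finite subgroups of $W$. By Lemma~\ref{basic}(3), the stabilizer is trivial. The right action is free by symmetry, so $M$ is a coupling.

Finally, if $V$ is an equivariant Markov operator on $L^2(M)$, then $VP$ is in the semigroup, so it fixes $L^2(M)$. Hence the only self-joining of $M$ is the diagonal one, and $M$ is reduced.
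\end{proof}

\begin{lemma}\label{group}
Let $(M,m)$ be a normalized reduced coupling with $MM\sim M$. Then $M$ is isomorphic to a locally compact second countable group containing $W$ as a lattice, with its Haar measure and the actions by left and right multiplication.
\end{lemma}

\begin{proof}
Write the factor map $MM\to M$ as $(u,v)\mapsto uv$. Both $(uv)w$ and $u(vw)$ are factor maps $MMM\to M$, so they agree. Let $X,X'$ be left and right fundamental domains in $M$.

\emph{Cancellation.} The space $\Lambda=M\times(M/W)$ is a coupling for the actions $h(u,[v])g=(hug,[g^{-1}v])$, and the first projection is a factor map to $M$. Let $\Lambda_1$ be the quotient of $M\times M$ by the diagonal right action, with $h[w,v]g=[hw,g^{-1}v]$. Identifying $\Lambda_1$ with $M\times X'$ or with $X'\times M$ shows that both actions are free and have Borel fundamental domains. The map $(u,[v])\mapsto[uv,v]$ is equivariant, so it is a factor map for the image measure on $\Lambda_1$. By $(\dagger)$, there is a measurable map $\kappa$ with $u=\kappa(uv,v)$ almost everywhere.

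\emph{Invariance.} Let $\rho_v$ be the image of $m$ under $u\mapsto uv$. This measure is left invariant and gives mass $1$ to $X$. Moreover $\rho_{gv}=\rho_v$ and $\int_X\rho_v\,dm(v)=m$. By associativity, $\rho_{vw}$ is the image of $\rho_v$ under right multiplication by $w$. Hence $\int_X\rho_{vw}\,dm(v)=\rho_w$.

Fix a Borel set $A\subseteq X$, and let $v,w$ be independent with law $m|_X$. The classes of $vw$ and $w$ in $W\backslash M$ have the same law, so $\rho_{vw}(A)$ and $\rho_w(A)$ have the same $L^2$-norm. The second is the conditional expectation of the first given $w$, so they are equal. Therefore $\rho_v$ and $m$ have the same image under right multiplication by $w$. For almost all $v,w$, the map $\kappa(\cdot,w)$ inverts this multiplication both $m$-almost and $\rho_v$-almost everywhere. So $\rho_v=m$ for almost every $v$.

\emph{The group.} Let $L$ be the Polish group of automorphisms of $(M,m)$, acting on the right. The right action embeds $W$ in $L$ as a discrete subgroup. We have shown that for almost every $v$, the map $u\mapsto uv$ is an element $R(v)$ of $L$. It satisfies $R(vw)=R(v)R(w)$ and $R(hvg)=hR(v)g$. The measure $\bar m=R_*m$ is left $W$-invariant and induces a probability measure on $W\backslash L$. The stabilizer $\G$ of that probability measure is a closed subgroup of $L$. It contains $W$, and it contains almost every $R(w)$ because $v\mapsto vw$ preserves $m$. So $\bar m$ is a non-zero $\sigma$-finite right invariant measure on the Polish group $\G$. By the Weil--Mackey theorem \cite[Theorem~7.1]{Mac}, $\G$ is locally compact and $\bar m$ is a Haar measure. Thus $W$ is a lattice in $\G$. The factor map $R:M\to\G$ is an isomorphism because $M$ is reduced.
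\end{proof}

\subsection{Proof of Proposition~\ref{taut}}

Let $(\nu_i)_{i\geq1}$ be dense in $\A_{C_0}$, and let $\nu=\sum2^{-i}\nu_i$. By Proposition~\ref{bound}, the $n$-th power of the coupling $\nu$ is joinable with some $\alpha_n\in\A_{C_0}$. Let $\gamma_N=\frac1N\sum_{n=1}^N\alpha_n$, and let $\gamma$ be the limit of a subsequence. We have $\gamma_N*\nu\sim\frac1N\sum_{n=2}^{N+1}\alpha_n$, and the right-hand side also converges to $\gamma$. Lemma~\ref{compact} gives $\gamma*\nu\sim\gamma$. Hence $\gamma*\alpha_n\sim\gamma$ for all $n$, then $\gamma*\gamma_N\sim\gamma$, and in the limit $\gamma*\gamma\sim\gamma$. By Lemmas~\ref{reduced} and~\ref{group}, the reduced factor of $\gamma$ is a locally compact group $\G$ containing $W$ as a lattice. In particular $\G$ is unimodular.

Let $\Omega$ be a coupling whose left fundamental domains have measure $1$. We claim that $\Omega$ has an equivariant map to $\G$ if and only if $\G\Omega\sim\G$, and that this map is unique. If $\Phi$ is such a map, then $(u,\omega)\mapsto u\Phi(\omega)$ is a factor map $\G\Omega\to\G$. As $\G$ is reduced, this also proves uniqueness. Conversely, let $\pi:\G\Omega\to\G$ be a factor map. Both $\pi(u'u,\omega)$ and $u'\pi(u,\omega)$ are factor maps $\G\G\Omega\to\G$, so they agree. Hence $\Phi(\omega)=u^{-1}\pi(u,\omega)$ is almost independent of $u$, and it is equivariant.

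By the claim, $\nu$ has an equivariant map to $\G$. So does each $\nu_i$, being absolutely continuous with respect to $\nu$. Thus $\gamma*\nu_i\sim\gamma$. By Lemma~\ref{compact}, $\gamma*\alpha\sim\gamma$ for all $\alpha\in\A_{C_0}$, so every such $\alpha$ has an equivariant map to $\G$. Finally, let $\Omega$ be any integrable coupling. After rescaling, $\Omega\sqcup\check\Omega$ is normalized and integrable, so it has a factor in $\A_{C_0}$. This gives the required map on $\Omega$. \qed

\section{Proof of the rigidity theorems}\label{s:proof}

Proposition~\ref{taut} is the implication from (1) to (3) in Theorem~\ref{main}. Theorem~\ref{lattices} follows by the method of Furman \cite{Fur} and Bader--Furman--Sauer \cite{BFS}, which we include for completeness.

\begin{proof}[Proof of Theorem~\ref{lattices}]
Let $\Omega$ be an integrable coupling with $W$ acting on the left and $H$ on the right. Then $(\Omega\times\Omega)/H$ is a self-coupling of $W$, which is integrable by the computation of Section~\ref{s:couplings}. Proposition~\ref{taut} gives an $H$-invariant map $\Psi:\Omega\times\Omega\to\G$ with $\Psi(g\omega,g'\omega')=g\Psi(\omega,\omega')g'^{-1}$. Uniqueness, applied to the self-coupling $(\Omega\times(W\backslash\Omega)\times\Omega)/H$, yields
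\[\Psi(\omega_1,\omega_2)\Psi(\omega_2,\omega_3)=\Psi(\omega_1,\omega_3).\]
Fix a generic $\omega_3$ and let $\Phi=\Psi(\cdot,\omega_3)$, so that $\Psi(\omega_1,\omega_2)=\Phi(\omega_1)\Phi(\omega_2)^{-1}$. By $H$-invariance, $\rho(h)=\Phi(\omega)^{-1}\Phi(\omega h)$ is almost independent of $\omega$. This defines a homomorphism $\rho:H\to\G$.

The map $(u,\omega)\mapsto u\Phi(\omega)$ from $\G\Omega$ to $\G$ is $H$-equivariant, and sends the measure to a Haar measure. Let $p\in L^1(\G)$ be the density of the image of a fundamental domain for $H$. Then $\sum_hp(u\rho(h))=1$ almost everywhere. Integrating over a compact set $K$ gives
\[\int p(u)\,\#\{h\mid u\rho(h)^{-1}\in K\}\,du<\infty .\]
Exhausting $\G$ by countably many compact sets shows that $\rho$ is proper, so it has finite kernel and discrete image. The image has finite covolume because $p$ is integrable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{qi}]
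The group $W$ is acylindrically hyperbolic \cite{MO}. By \cite[Theorems~A and~1.4]{BFS2}, the embedding $W\subseteq\G$ is virtually isomorphic to an irreducible lattice in a semisimple Lie group, to a higher rank $S$-arithmetic lattice (up to tree extension), or to a lattice in a totally disconnected group, possibly discrete. As $W$ virtually surjects onto $\Z$, Margulis's normal subgroup theorem \cite{Mar} excludes higher rank, and rank one is excluded by assumption. So $\G$ has a compact open subgroup $O$.

The covolume of a lattice $\Lambda$ in $\G$ is the sum of $\mathrm{vol}(O)/|\Lambda\cap gOg^{-1}|$ over the double cosets $\Lambda gO$. If $\Lambda$ has bounded finite subgroups, the sum has finitely many terms, so $\Lambda$ is cocompact. This applies to $W$ and to the image of $H$, which are therefore quasi-isometric.
\end{proof}

\section{Lack of rigidity in the presence of a small splitting}\label{s:converse}

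We drop the standing assumption, and complete the proof of Theorem~\ref{main}.

\begin{proof}[Proof that (3) implies (2)]
Let $G$ have finite index in $W$, and let $\alpha\in\operatorname{Aut}(G)$. The quotient of $W\times W$ by $(w\alpha(g),w')\sim(w,gw')$ is an integrable coupling. The image $a\in\G$ of the class of $(1,1)$ satisfies $\alpha(g)a=ag$. So the normalizer $N$ of $G$ in $\G$ surjects onto $\operatorname{Aut}(G)$. The kernel is open, because $G$ is discrete and finitely generated. As $N$ is closed, $G$ is a lattice in $N$ \cite[Lemma~1.6]{Rag}, so $N/G$ is compact. Hence $\Out(G)$ is finite.
\end{proof}

\begin{proof}[Proof that (2) implies (1)]
Suppose that a small set $K$ separates $\Gamma$. Let $K_1,u,v$ be as in the definition, and write $S\setminus K=S_1\sqcup S_2$ with both parts non-empty and no edge between them. Let $G$ be the kernel of $W\to(\Z/2\Z)^S$, which is torsion-free. Let $G_K=G\cap W_K=G\cap W_{K_1}$ and $z=(uv)^2$. Then $z$ centralizes $G_K$. Since $G$ retracts onto $\langle z\rangle$, the class of $z$ in $H_1(G;\mathbb Q)$ is non-zero. We will find an automorphism of $G$ acting with infinite order on $H_1(G;\mathbb Q)$.

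The group $G$ acts on the Bass--Serre tree of $W_{K\cup S_1}*_{W_K}W_{K\cup S_2}$. The quotient is the complete bipartite graph with parts of sizes $2^{|S_1|}$ and $2^{|S_2|}$, so none of its edges is separating.

If $u,v\in K\cup S_i$ for some $i$, then $z$ fixes an endpoint of the base edge. So $G$ is an HNN extension over $G_K$, with stable letter $t$ and with $z$ in the base group. The Dehn twist $t\mapsto zt$ is as required.

Otherwise we may assume that $u\in S_1$ and $v\in S_2$. Then $u$ and $v$ centralize $G_K$. All edges on the axis of $z$ have stabilizer $G_K$, and the axis covers a $4$-cycle of the quotient graph. Suppose that the quotient graph is larger than this cycle. Then one can delete an edge of the cycle so that a second edge of the cycle remains non-separating. Taking $z$ as the stable letter of the first edge and $t$ as that of the second, we get
\[G=\langle G_0,t,z\mid t^{-1}ct=\theta(c),\ [z,c]=1\ \ (c\in G_K)\rangle\]
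for a subgroup $G_0$ containing $G_K$ and an embedding $\theta:G_K\to G_0$. Again $t\mapsto zt$, fixing $G_0$ and $z$, is as required.

There remains the case $S=K\cup\{u,v\}$. Then $W=W_{K_1}\times W_{S\setminus K_1}$, and the second factor is infinite and virtually free. So $G=G_K\times F$ with $F$ free and non-trivial. If $F$ is not cyclic, use a Nielsen automorphism of $F$. If $F=\langle z\rangle$, then $K_1$ is not a clique, since $W$ is not virtually cyclic. So there is a surjection $\chi:G_K\to\Z$, and we use $c\mapsto cz^{\chi(c)}$.
\end{proof}

\end{document}
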